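# Arithmetic regularity and counting for all polynomial patterns, and the complexity of polynomial progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Altman proved an arithmetic regularity lemma and a counting lemma for all systems of linear forms. We extend them to all polynomial patterns. As an application, we show that the true complexity and the Host–Kra complexity of every polynomial progression are equal, and we compute them algebraically. For a progression with $t+1$ terms they are at most $t-1$, as was conjectured. We disprove their conjectured equality with the Weyl complexity, and show that it first fails at Weyl complexity $3$.

## 1. Introduction

A *pattern* is a polynomial map $P=(P_0,\dots,P_t):\mathbb Z^D\to\mathbb Z^{t+1}$ with $P(0)=0$ and every $P_j$ nonconstant. A *progression* is a pattern $P_j(x,y)=x+R_j(y)$ on $\mathbb Z^2$, where $t\ge1$ and $R_0=0,R_1,\dots,R_t$ are distinct.

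### 1.1 Previous results

The regularity and counting lemmas of Green and Tao [GT1] apply to linear patterns satisfying the flag condition. Candela and Sisask [CS] gave periodic versions, and Altman [A] removed the flag condition. Kuca [K1, K2] proved a counting lemma for *homogeneous* progressions, meaning those for which all identities $\sum_jQ_j(P_j)=0$ are sums of identities $\sum_jc_jP_j^k=0$. He showed that its conclusion fails for every other progression. Leibman [L3] studied the corresponding orbit closures qualitatively.

A main use of such lemmas is to determine the complexity of a pattern. For a large prime $N$, and for a progression and an invertible probability-preserving system $(X,\mu,T)$ respectively, put
$$\Lambda_P(f)=\mathbb E_{x\in(\mathbb Z/N\mathbb Z)^D}\prod_jf_j(P_j(x)),\qquad I_P(f)=\lim_{N\to\infty}\mathbb E_{y\in[N]}\int\prod_jf_j\circ T^{R_j(y)}\,d\mu .$$
Let $Z_m$ be the $m$-th Host–Kra factor. Following [K2], we define four complexities at an index $i$.

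* The *true complexity* $\mathcal T_i$ is the least $m\ge0$ with the following property. For each $\varepsilon>0$ there is $\delta>0$ such that $|\Lambda_P(f)|\le\varepsilon$ for all large primes $N$ and all $1$-bounded $f_j$ with $\|f_i\|_{U^{m+1}}\le\delta$.
* The *Host–Kra complexity* $\mathcal{HK}_i$ is the least $m\ge0$ such that $\mathbb E(f_i|Z_m)=0$ implies $I_P(f)=0$ in every totally ergodic system.
* The *Weyl complexity* $\mathcal W_i$ is defined in the same way using only Weyl systems.
* The *algebraic complexity* $\mathcal A_i$ is the largest degree of $Q_i$ in a polynomial identity $\sum_jQ_j(P_j)=0$.

Kuca [K2] conjectured that every progression satisfies
$$\mathcal T_i=\mathcal{HK}_i=\mathcal W_i=\mathcal A_i\le t-1. \tag{1}$$
The equality of Host–Kra and Weyl complexity, and the upper bound, go back to Bergelson, Leibman and Lesigne [BLL]; see also [L3], [F2] and [K3, Problem 33].

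Kuca proved that $\mathcal W_i=\mathcal A_i\le\min(\mathcal T_i,\mathcal{HK}_i)$ always holds. He also proved (1) for homogeneous progressions, which include those with $\max_i\mathcal A_i\le1$. Frantzikinakis [F1] settled the ergodic problem for $t\le3$. In general $\mathcal{HK}_i$ and $\mathcal T_i$ are finite by [HK1, L2] and [P, Proposition 2.2]. To my knowledge, the general upper bounds for them all depended on the degrees of the $R_j$.

### 1.2 Regularity and counting

We use the terminology of [GT1, GT2]. Let $G/\Gamma$ be a filtered nilmanifold of degree at most $s$, with Lie algebra filtration $(\mathfrak g_k)$. It has *complexity at most $M$* if $\dim G\le M$ and it is equipped with an $M$-rational adapted Mal'cev basis. Put
$$\mathfrak p=\bigoplus_{k=1}^s\mathfrak g_kn^k,\qquad \mathfrak p_{>k}=\bigoplus_{l>k}\mathfrak g_ln^l .$$
Under the pointwise bracket, $\mathfrak p$ is a nilpotent Lie algebra and each $\mathfrak p_{>k}$ is an ideal. Write $*$ for the Baker–Campbell–Hausdorff product. The polynomial sequences with $g(0)=1$ are exactly the sequences $g=\exp p$ with $p\in\mathfrak p$.

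The Mal'cev basis gives coordinates on $\mathfrak p$. A subalgebra $\mathfrak s\le\mathfrak p$ has *height at most $M$* if it is spanned by integer vectors with entries of size at most $M$. A *character of $\mathfrak s$ of height at most $A$* is a Lie homomorphism $\eta:\mathfrak s\to\mathbb R$ given by a linear form with integer coefficients of size at most $A$. Its *degree* is the least $k$ with $\eta(\mathfrak s\cap\mathfrak p_{>k})=0$.

**Definition.** An element $p\in\mathfrak s$ is *$(A,N)$-irrational in $\mathfrak s$* if
$$\|\eta(p)\|_{\mathbb R/\mathbb Z}\ge A/N^{\deg\eta} \tag{2}$$
for all nonzero characters $\eta$ of height at most $A$. It is *$(A,\infty)$-irrational* if $\eta(p)\notin\mathbb Z$ for these $\eta$. It is *irrational* if this holds for all $A$.

Write $q(P(x))=(q(P_j(x)))_j$. Let $\mathfrak s^P\le\mathfrak g^{t+1}$ be the Lie algebra generated by all $q(P(x))$ with $q\in\mathfrak s$ and $x\in\mathbb Z^D$. It is rational. Let $\mu_P$ be the Haar probability measure on the image of $\exp\mathfrak s^P$ in $(G/\Gamma)^{t+1}$.

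**Theorem 1 (counting).** *Let $P$ be any pattern. Let $M\ge2$ bound the complexity of $G/\Gamma$, the height of $\mathfrak s$, and the heights of the coefficients of $P$. If $p$ is $(A,N)$-irrational in $\mathfrak s$ and $g=\exp p$, then every Lipschitz $F$ satisfies*
$$\Big|\mathbb E_{x\in[N]^D}F\big(g(P(x))\Gamma^{t+1}\big)-\int F\,d\mu_P\Big|\le M^CA^{-c}\|F\|_{\rm Lip}.$$
*Here $C,c>0$ depend only on $\dim G,s,t,D,\deg P$. If $P$ is linear, then (2) is needed only for characters that depend on a single coefficient of their argument.*

This contains Altman's counting lemma. Given his subspaces $S_k$, let $\mathfrak s$ be generated by the $S_kn^k$. For linear $P$, the algebra $\mathfrak s^P$ is then his $\mathfrak g^P(S_\bullet)$. A nonzero character depending only on the coefficient of $n^k$ is nonzero on $S_kn^k$. So his linear irrationality gives the required cases of (2), up to a factor $M^{O(1)}$ in $A$.

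His hypothesis is too weak for nonlinear patterns. The progression $(x,x+y,x+2y,x+y^2)$, studied in [K2], satisfies $P_0^2-2P_1^2+P_2^2=2(P_3-P_0)$. Along it, the distribution of $(\alpha n,\beta n^2)$ depends on rational relations between $\alpha$ and $\beta$, which linear irrationality does not see.

**Theorem 2 (regularity).** *Given $s\ge1$, $t\ge0$, $\varepsilon>0$ and a growth function $\mathcal F$, there is $M_0$ with the following property. Let $f_0,\dots,f_t$ be $[0,1]$-valued functions on (a) $[N]$, or (b) $\mathbb Z/N\mathbb Z$ with $N>M_0$ prime. Then there are $M\le M_0$ and decompositions*
$$f_j=f_j^{\rm nil}+f_j^{\rm sml}+f_j^{\rm unf},\qquad\|f_j^{\rm sml}\|_2\le\varepsilon,\qquad\|f_j^{\rm unf}\|_{U^{s+1}}\le1/\mathcal F(M),$$
*with $f_j^{\rm nil}+f_j^{\rm sml}$ taking values in $[0,1]$. Moreover, there are $G/\Gamma$ of degree at most $s$ and complexity at most $M$, a subalgebra $\mathfrak s$ of height at most $M$, a sequence $g=\exp p$ with $p\in\mathfrak s$, and $[0,1]$-valued functions $F_j$ of Lipschitz norm at most $M$, such that respectively:*

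*(a) $f_j^{\rm nil}(n)=F_j(g(n)\Gamma,\ n\bmod L,\ n/N)$ for some $L\le M$, and $p$ is $(\mathcal F(M),N)$-irrational in $\mathfrak s$;*

*(b) $f_j^{\rm nil}(n)=F_j(g(n)\Gamma)$, the orbit $g(n)\Gamma$ is $N$-periodic, and $p$ is $(\mathcal F(M),\infty)$-irrational in $\mathfrak s$.*

Nonlinear patterns on $[N]^D$ leave the interval $[N]$, so (b) is the version we use to count them. In that case we may apply Theorem 1 at a large multiple of $N$. It then evaluates $\Lambda_P(f^{\rm nil})$ for every pattern $P$.

### 1.3 Complexity

An *$r$-relation* of $P$ is a tuple of polynomials $Q_j\in\mathbb R[u_1,\dots,u_r]$ such that
$$\sum_{j=0}^tQ_j\big(P_j(x_1),\dots,P_j(x_r)\big)=0\qquad(x_1,\dots,x_r\in\mathbb R^D).$$
Let $\sigma_i(P)$ be the supremum of $\deg Q_i$ over all $r$ and all $r$-relations. Degrees are total degrees, and $\deg0=0$. Allowing only $r=1$ would give $\mathcal A_i$.

**Theorem 3.** *Every progression satisfies $\mathcal T_i=\mathcal{HK}_i=\sigma_i$. In every ergodic system, $\mathbb E(f_i|Z_{\max(\sigma_i,1)})=0$ implies $I_P(f)=0$. The equality $\mathcal T_i=\sigma_i$ holds for every pattern whose true complexities are all finite.*

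**Theorem 4.** *Every progression satisfies*

*(i) $\sigma_i\le t-1$;*

*(ii) $\mathcal A_i\le\sigma_i\le\max(\mathcal A_i,\,2\mathcal A_i-2)$.*

*Furthermore, (iii) the progression*
$$x,\ x+y,\ x+2y,\ x+3y,\ x+4y,\ x+y^3+2y^2,\ x+y^3-2y^2,\ x+y^3+2y$$
*has $\max_i\mathcal A_i=3$ and $\max_i\sigma_i=4$.*

Together with Kuca's identity $\mathcal W_i=\mathcal A_i$, these theorems decide every part of (1). The equality $\mathcal T_i=\mathcal{HK}_i$ and the bound $t-1$ are true. In particular, **$U^t$ controls every $(t+1)$-term polynomial progression, whatever its degree**. Arithmetic progressions show that this is sharp. The equality $\mathcal{HK}_i=\mathcal W_i$ holds when $\mathcal W_i\le2$, and can fail when $\mathcal W_i=3$.

## 2. Proof of Theorem 1

Implied constants in this section depend on $\dim G,s,t,D$ and $d=\deg P$.

We use the Green–Tao equidistribution theorem for boxes with equal sides [GT2, Theorem 8.6 and erratum]. Suppose that a polynomial orbit $h$ on $[N]^D$ is not $\delta$-equidistributed in a nilmanifold with a $1/\delta$-rational Mal'cev basis, where $\delta<1/2$. Then there is a nontrivial horizontal character $\xi$ of modulus at most $\delta^{-O(1)}$ such that, for $\alpha\neq0$, the coefficient of $\binom x\alpha$ in $\xi\circ h$ is within $\delta^{-O(1)}N^{-|\alpha|}$ of an integer.

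The algebra $\mathfrak s^P$ is generated by the coefficients of $q(P(x))$, with $q$ in a basis of $\mathfrak s$. It therefore has height $M^{O(1)}$. Put $H=\exp\mathfrak s^P$. The groups $H\cap G_{\lceil k/d\rceil}^{t+1}$ form a filtration of $H$ to which $g(P(x))$ is adapted. By [GT2, Proposition A.10 and Lemma A.17], the nilmanifold $H/(H\cap\Gamma^{t+1})$ has an adapted $M^{O(1)}$-rational Mal'cev basis whose vectors have height $M^{O(1)}$. Restricting $F$ to it increases the Lipschitz norm by a factor at most $M^{O(1)}$.

Suppose that the error in Theorem 1 exceeds $\delta\|F\|_{\rm Lip}$, where $\delta<1/2$. Apply the equidistribution theorem and regard $\xi$ as a Lie homomorphism $\mathfrak s^P\to\mathbb R$. Define linear forms $\eta_\alpha$ on $\mathfrak s$ by
$$\xi\big(q(P(x))\big)=\sum_{\alpha\ne0}\eta_\alpha(q)x^\alpha .$$
Multiply $\xi$ by an integer of size $M^{O(1)}$ to clear denominators, including those from passing to the monomial basis. Then, for some $B\le(M/\delta)^{O(1)}$, each $\eta_\alpha$ is given by integer coefficients of size at most $B$, and
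$$\|\eta_\alpha(p)\|_{\mathbb R/\mathbb Z}\le B/N^{|\alpha|}.$$

For each $x$, the map $q\mapsto q(P(x))$ is a Lie homomorphism. Hence every $\eta_\alpha$ is a character of $\mathfrak s$. Since $P(0)=0$, the form $\eta_\alpha$ vanishes on $\mathfrak s\cap\mathfrak p_{>|\alpha|}$, so $\deg\eta_\alpha\le|\alpha|$. Some $\eta_\alpha$ is nonzero, because the elements $q(P(x))$ generate $\mathfrak s^P$. Now (2) forces $A\le B$, which gives the stated bound.

If $P$ is linear, then $\eta_\alpha(q)$ depends only on the coefficient of $n^{|\alpha|}$ in $q$. ∎

## 3. Proof of Theorem 2

We start from the non-irrational regularity lemma. For a single function, it gives the decomposition in Theorem 2 with $f^{\rm nil}(n)=F(g(n)\Gamma)$ and with no irrationality assertion. In case (b) the orbit is $N$-periodic. See [GT1, Proposition 2.7] for (a) and [CS, §3] for (b).

Since $\mathcal F$ is arbitrary, replacing $M$ by $O_M(1)$ is harmless. There are only finitely many nilmanifolds, subalgebras and characters of given complexity and height. So anything determined by these data has bounded complexity.

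The lemma extends to several functions by induction. Suppose it holds for two families, with the bound $B(\mathcal F)$ on $M$ for the second. Put $\mathcal F_a(b)=\mathcal F(a+b)$. Regularise the first family with a growth function dominating $a\mapsto\mathcal F(a+B(\mathcal F_a))$, obtaining complexity $a$. Then regularise the second with $\mathcal F_a$, and take the product nilmanifold.

Write $g(0)=h\gamma$ with $h$ bounded and $\gamma\in\Gamma$. Replacing $g$ by $h^{-1}g\gamma^{-1}$ and $F_j$ by $F_j(h\,\cdot)$, we may assume that $g=\exp p_0$ with $p_0\in\mathfrak p$. Let $M_1$ be the complexity at this point. Below we achieve irrationality with a final complexity bounded in terms of $M_1,s,\mathcal F$. Choosing the initial growth function large enough then gives the required bound on $f_j^{\rm unf}$.

**Case (a).** The lexicographic induction here follows [A]. Fix a growth function $\mathcal F'$. We maintain a bound $M'\ge M_1$ and a factorisation $p_0=\beta*p*\rho$ in $\mathfrak p$ such that:

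* $p$ lies in a subalgebra $\mathfrak s$ of height at most $M'$;
* the coefficient of $n^k$ in $\beta$ has size at most $M'/N^k$;
* $\rho$ has rational coordinates with a common denominator at most $M'$.

Initially $\mathfrak s=\mathfrak p$ and $\beta=\rho=0$.

Suppose that $p$ is not $(\mathcal F'(M'),N)$-irrational in $\mathfrak s$. Then some nonzero character $\eta$, of degree $k$ and height at most $\mathcal F'(M')$, satisfies $\eta(p)=a+\theta$ with $a\in\mathbb Z$ and $|\theta|<\mathcal F'(M')/N^k$. Extend $\eta$ to a Lie homomorphism on $\tilde{\mathfrak s}=\mathfrak s+\mathfrak p_{>k}$ that vanishes on $\mathfrak p_{>k}$. By the minimality of $k$, there is a rational $v\in\tilde{\mathfrak s}\cap\mathfrak g_kn^k$ of bounded height with $\eta(v)=1$. Make the replacements
$$\beta\to\beta*(\theta v),\qquad p\to(-\theta v)*p*(-av),\qquad\rho\to(av)*\rho,\qquad\mathfrak s\to\ker(\eta|_{\tilde{\mathfrak s}}).$$

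The three conditions persist, with $M'$ replaced by $O_{M',\mathcal F'}(1)$. The dimension of the image of $\mathfrak s$ in $\mathfrak p/\mathfrak p_{>j}$ does not increase for $j<k$, and it drops for $j=k$. The vector of these dimensions therefore decreases lexicographically. So the process stops after $O_{M_1,s}(1)$ steps.

We now absorb $\beta$ and $\rho$, as in [GT1, §2]. The elements $\exp\rho(n)$ lie in a lattice $\Gamma^+\supseteq\Gamma$ depending only on $M'$ and the nilmanifold. The sequence $\exp(\rho(n))\Gamma$ has a period $L=O_{M'}(1)$. Let $\Gamma'$ be the normal core of $\Gamma$ in $\Gamma^+$. The functions
$$(h\Gamma',\ n\bmod L,\ y)\mapsto F_j\big(\exp(\beta(Ny))\,h\exp(\rho(n))\Gamma\big),\qquad y\in[0,1],$$
are well defined and have Lipschitz norm $O_{M'}(1)$. Passing to a Mal'cev basis for $\Gamma'$ changes heights and the irrationality parameter by factors $O_{M'}(1)$. Taking $\mathcal F'$ large enough proves (a).

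**Case (b).** Let $\mathfrak p_{\mathbb Z}$ be the set of integer vectors in $\mathfrak p$. Choose a sufficiently divisible $L=O_{M_1}(1)$ and put $\Delta=L\mathfrak p_{\mathbb Z}$. By the Baker–Campbell–Hausdorff formula and polynomial interpolation:

* $*$ is given by integer polynomials in a basis of $\Delta$;
* $q\in\Delta$ implies $\exp q(\mathbb Z)\subseteq\Gamma$, which in turn implies $q\in L^{-1}\mathfrak p_{\mathbb Z}$.

In particular, $\Delta_N=\mathbb Z[1/N]\cdot\Delta$ is a group under $*$.

Periodicity gives $\exp p_0(N\mathbb Z)\subseteq\Gamma$, so $p_0\in L^{-1}N^{-s}\mathfrak p_{\mathbb Z}$. Choose $b\equiv1\pmod N$ divisible by $L^2$. Then $p(n)=p_0(bn)$ lies in $\Delta_N$ and defines the same sequence in $G/\Gamma$ as $p_0$. Starting from $\mathfrak s=\mathfrak p$, we maintain $p\in\mathfrak s\cap\Delta_N$, with $\mathfrak s$ of height at most some $M'\ge M_1$.

Suppose that a nonzero character $\eta$ of height at most $\mathcal F(M')$ has $\eta(p)\in\mathbb Z$. Write $\eta(\mathfrak s\cap\Delta)=a\mathbb Z$, where $a$ is a bounded positive integer. Then $\eta(p)\in\mathbb Z\cap a\mathbb Z[1/N]$, and this set is $a\mathbb Z$ when $N>a$. Choose $\rho\in\mathfrak s\cap\Delta$ with $\eta(\rho)=\eta(p)$. Replace $p$ by $p*(-\rho)$ and $\mathfrak s$ by $\ker\eta$.

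This preserves the sequence in $G/\Gamma$ and lowers $\dim\mathfrak s$. There are at most $\dim\mathfrak p$ steps, so all the numbers $M'$ and $a$ are bounded in terms of $M_1,s,\mathcal F$. Take $M_0$ larger than these bounds. ∎

## 4. An invariance property of $\mu_P$

Fix a rational subalgebra $\mathfrak s$. Let $\mathfrak k_m$ be the span of all brackets
$$[b_1,[b_2,\dots,[b_{r-1},b_r]\dots]],\qquad r\ge1,$$
where $b_l$ is the coefficient of $n^{k_l}$ in an element of $\mathfrak s$, and $\sum_l k_l\ge m$. By the Jacobi identity, the groups $K_m=\exp\mathfrak k_m$ form a rational filtration of $K_1$. Every element of $\mathfrak s$ is adapted to it.

Let $Y=K_1\Gamma/\Gamma$, with Haar measure $\nu$. Since $P_j$ takes infinitely many values, the $j$-th projection of $\mathfrak s^P$ is $\mathfrak k_1$. So every marginal of $\mu_P$ is $\nu$.

For $F\in C(Y)$, let $E_mF$ be the average of $F$ along the compact orbits of $K_{m+1}$. The operator $E_m$ is an orthogonal projection in $L^2(\nu)$. For $p\in\mathfrak s$, the sequence $E_mF(\exp(p(n))\Gamma)$ is a nilsequence of degree at most $m$. The function $E_0F$ is constant.

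Write $\iota_i:\mathfrak g\to\mathfrak g^{t+1}$ for the inclusion of the $i$-th factor.

**Proposition 5.** *If $\sigma_i(P)\le m$, then $\iota_i(\mathfrak k_{m+1})\subseteq\mathfrak s^P$. Consequently, for $F_j\in C(Y)$,*
$$\Big|\int F_0\otimes\dots\otimes F_t\,d\mu_P\Big|\le\|E_mF_i\|_{L^2(\nu)}\prod_{j\ne i}\|F_j\|_\infty .$$

*Proof.* Let $(\lambda_0,\dots,\lambda_t)$ be a linear form on $\mathfrak g^{t+1}$ that vanishes on $\mathfrak s^P$. For $q_1,\dots,q_r\in\mathfrak s$, put
$$Q_j(u_1,\dots,u_r)=\lambda_j\big([q_1(u_1),[q_2(u_2),\dots,q_r(u_r)]\dots]\big).$$
The iterated bracket of $q_1(P(x_1)),\dots,q_r(P(x_r))$ lies in $\mathfrak s^P$. So $(Q_j)$ is an $r$-relation, and $\deg Q_i\le m$. Taking coefficients gives $\lambda_i(\mathfrak k_{m+1})=0$. This proves the inclusion.

It follows that $\mu_P$ is invariant under $K_{m+1}$ acting on the $i$-th coordinate alone. We may therefore replace $F_i$ by $E_mF_i$ in the integral, and the bound follows. ∎

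## 5. True complexity

### 5.1 The bound $\mathcal T_i\le\sigma_i$

We follow the scheme of [GT1, §7]. Assume that all $\mathcal T_j$ are finite and that $m=\sigma_i$ is finite. Choose $s\ge\max(1,m,\mathcal T_0,\dots,\mathcal T_t)$.

Apply Theorem 2(b) to the positive and negative parts of the real and imaginary parts of the $f_j$, and recombine. All resulting functions are $O(1)$ in absolute value. Take $\mathcal F$ to grow quickly in terms of $P$ and $\varepsilon$, and take $N$ large.

By the Schwartz–Zippel lemma, $P_j$ takes each value with probability $O(1/N)$. So the small parts contribute $O(\varepsilon)$ to $\Lambda_P(f)$. The uniform parts also contribute $O(\varepsilon)$, by the choice of $s$. Put $\phi=E_mF_i$. Theorem 1 and Proposition 5 give
$$|\Lambda_P(f)|\ll\varepsilon+\|\phi\|_{L^2(\nu)}.$$

The sequence $\psi(n)=\phi(g(n)\Gamma)$ is a nilsequence of degree at most $m$ and complexity $O_M(1)$. Theorem 1 for the one-term pattern $n\mapsto n$ gives
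$$\|\phi\|_2^2=\int F_i\bar\phi\,d\nu=\mathbb E_nf_i^{\rm nil}\bar\psi+O(\varepsilon)=\mathbb E_n(f_i-f_i^{\rm unf})\bar\psi+O(\varepsilon).$$

We now use the converse to the inverse theorem [GTZ1, Appendix G]. It says that a bounded function has correlation at most $\varepsilon$ with such a nilsequence once its $U^{m+1}$ norm is small enough in terms of $m,M,\varepsilon$. (The cyclic version follows from the interval version by cutting into short intervals, and the case $m=0$ is trivial.)

If $\|f_i\|_{U^{m+1}}\le1/\mathcal F(M_0)$, then $\|f_i-f_i^{\rm unf}\|_{U^{m+1}}\le2/\mathcal F(M)$. Hence $\|\phi\|_2^2\ll\varepsilon$, and $|\Lambda_P(f)|\ll\varepsilon^{1/2}$. ∎

### 5.2 The bound $\mathcal T_i\ge\sigma_i$

After dilating $x$, we may assume that $P$ has integer coefficients. Let $(Q_j)$ be an $r$-relation with $\deg Q_i=m\ge1$, and let $d=\max_j\deg Q_j$. We show that $U^m$ does not control the $i$-th function.

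For $v\in\mathbb R^{r\times d}$, define $\Phi_j(v)$ by replacing each monomial $\prod_lu_l^{k_l}$ of $Q_j$ with $\prod_lv_{l,k_l}$, where $v_{l,0}=1$. Thus $\Phi_j$ is affine in each row of $v$.

Let $V_P$ be the linear span of the vectors $(P_j(x)^k)_{0\le j\le t,\,1\le k\le d}$. It is also their affine span, because $P(0)=0$. Regard $W_P=V_P^{\oplus r}$ as a rational subspace of $(\mathbb R^{r\times d})^{t+1}$, with one copy of $V_P$ for each row. Extending the relation affinely, one row at a time, gives
$$\sum_j\Phi_j(v^{(j)})=0\qquad\text{for }(v^{(j)})_j\in W_P. \tag{3}$$

Put $a_l=\lfloor N^{l/(r+1)}\rfloor$ and $v(n)=(a_ln^k/N)_{l,k}\in\mathbb T^{r\times d}$. The tuple $(v(P_j(x)))_j$ lies in the subtorus defined by $W_P$, and it equidistributes there as $N\to\infty$. Indeed, a character nontrivial on this subtorus pulls back to $e(\sum_la_lS_l(x)/N)$. Here the $S_l$ are fixed integer polynomials without constant term, not all zero. For large $N$ the polynomial $\sum_la_lS_l$ is nonconstant modulo $N$, so the average is $o(1)$ by Weyl's inequality. The same holds for the cube pattern $C=(x+\omega\cdot h)_{\omega\in\{0,1\}^m}$.

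Choose a continuous $\chi:\mathbb R^{r\times d}\to[0,1]$ with $\chi(0)=1$ and with small support. We require that a tuple of points of the support which is congruent modulo integers to a point of $W_P$ must lie in $W_P$, and likewise for $W_C$. This is possible because both spaces are rational. Regard $\chi\,e(\theta\Phi_j)$ as a function on the torus, and let $f_j$ be its composition with $v(n)$.

By (3), as $N\to\infty$ the count $\Lambda_P(f)$ tends to a positive limit independent of $\theta$. On the other hand, for a constant $c>0$,
$$\|f_i\|_{U^m}^{2^m}\longrightarrow c\int_{W_C}\prod_\omega\chi(v^{(\omega)})\;e\Big(\theta\sum_\omega(-1)^{|\omega|}\Phi_i(v^{(\omega)})\Big).$$
The phase is a polynomial on $W_C$ that vanishes at $0$. At the points $v^{(\omega)}_{l,k}=(x_l+\omega\cdot h_l)^k$ it is a general $m$-fold difference of $Q_i$, so it is nonconstant. A nonconstant polynomial pushes an integrable density forward to an absolutely continuous measure. By the Riemann–Lebesgue lemma, the integral tends to $0$ as $\theta\to\infty$. Hence $\mathcal T_i\ge m$. ∎

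## 6. Host–Kra complexity

Let $P$ be a progression. We use the following standard facts.

* **(E1)** There is $s$ such that, in every ergodic system, $I_P(f)$ exists and is unchanged when each $f_j$ is replaced by $\mathbb E(f_j|Z_s)$ [HK1, L2].
* **(E2)** Each $Z_s$ is an inverse limit of nilsystems. The Host–Kra seminorm $|\!|\!|f|\!|\!|_m$ vanishes exactly when $\mathbb E(f|Z_{m-1})=0$. A factor that is also a factor of an ergodic $m$-step nilsystem is contained in $Z_m$. For $m,L\ge1$ we have $Z_m(T^L)=Z_m(T)$. See [HK2].
* **(E3)** An ergodic nilsystem is minimal and uniquely ergodic. If $T^L$ preserves the connected component $X_0$ of a point $x_0$, then $(X_0,T^L)$ is a totally ergodic nilsystem. Moreover, $X_0$ is a filtered nilmanifold on which $T^{Ln}x_0$ is a polynomial orbit starting at the identity. Polynomial orbits have the same limiting distribution along all Følner sequences. See [L1, HK2].
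* **(E4)** A polynomial orbit of degree $m\ge1$ is a continuous image of an orbit in an ergodic $m$-step nilsystem [GTZ2, Appendix C].

By (E3), continuous functions on an ergodic nilsystem satisfy
$$I_P(f)=\lim_{N\to\infty}\mathbb E_{x\in[N]^2}\prod_jf_j(T^{P_j(x)}x_0). \tag{4}$$
In the same way, $|\!|\!|f|\!|\!|_m^{2^m}$ is the corresponding average over the cube pattern $C$.

### 6.1 The upper bound

Let $m=\sigma_i$ in the totally ergodic case, and $m=\max(\sigma_i,1)$ in the ergodic case. By (E1), (E2) and $L^2$ approximation, it suffices to prove
$$|I_P(f)|\ll_X\|\mathbb E(f_i|Z_m)\|_2 \tag{5}$$
for continuous $1$-bounded $f_j$ on an ergodic nilsystem $X$. If $m=0$, then $X$ is connected.

Write $X_0=G/\Gamma$ and $T^{Ln}x_0=\exp(p(n))\Gamma$. Start with $\mathfrak s=\mathfrak p$. If a nonzero character has $\eta(p)\in\mathbb Z$, choose a rational $\rho\in\mathfrak s$ with $\eta(\rho)=\eta(p)$, and pass to $p*(-\rho)\in\ker\eta$. After finitely many steps, the original sequence is written as $p'*\rho$, with $p'$ irrational in a rational subalgebra and $\rho\in\mathfrak p$ rational.

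For some $L'$ we have $\exp\rho(L'\mathbb Z)\subseteq\Gamma$. Dilating $n$ by $L'$ is a rational automorphism of $\mathfrak p$. So, after enlarging $L$, we may assume that $p$ itself is irrational in some $\mathfrak s$. By minimality, $X_0$ is then the space $Y$ of Section 4.

Choose $L''$ such that, for each $b\in[L'']^2$, the map
$$P^b(x)=\big(P(L''x+b)-P(b)\big)/L$$
is integer-valued. Affine changes of variables match the relations of $P^b$ with those of $P$, so $\sigma_i(P^b)=\sigma_i(P)$. Split (4) into residue classes modulo $L''$. By Theorem 1 and Proposition 5, the limit over the class $b$ is at most $\|\phi\|_{L^2(\nu)}$ in absolute value, where
$$\phi=E_m\big(f_i\circ T^{P_i(b)}|_Y\big).$$

Extend $\phi$ by zero to $X$. We claim that it is $Z_m$-measurable. For $m=0$ it is constant. For $m\ge1$, the sequence $\phi(T^{Ln}x_0)$ is a nilsequence of degree at most $m$. By (E4), its shift-orbit closure is a uniquely ergodic factor both of $(Y,T^L)$ and of an ergodic $m$-step nilsystem. The claim now follows from (E2).

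Consequently,
$$\|\phi\|_{L^2(\mu)}^2=\langle f_i\circ T^{P_i(b)},\phi\rangle\le\|\mathbb E(f_i|Z_m)\|_2\,\|\phi\|_{L^2(\mu)}.$$
This proves (5). ∎

### 6.2 The lower bound

Take an $r$-relation in which $Q_i$ contains a monomial $u^k$ of degree $m\ge1$. Setting $x_l=0$ whenever $k_l=0$, we may assume that all $k_l\ge1$. Let $d=\max_j\deg Q_j$.

Let $\mathfrak m$ be the maximal ideal of $\mathbb R[z_1,\dots,z_r]/(z_1,\dots,z_r)^{d+1}$. Let $\mathfrak g_a$ consist of the strictly upper triangular $(r+1)\times(r+1)$ matrices with entries in $\mathfrak m^a$. Let $\Gamma$ consist of the matrices in $G=\exp\mathfrak g_1$ whose entries have integer coefficients. Writing $\mathsf e_{a,b}$ for the matrix units, let $\mathfrak s$ be generated by
$$q_l(n)=(e^{nz_l}-1)\,\mathsf e_{l,l+1}\qquad(1\le l\le r).$$
If $1,\alpha_1,\dots,\alpha_r$ are rationally independent, then $p=\sum_l\alpha_lq_l$ is irrational in $\mathfrak s$. Put $g=\exp p$.

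By (E3) and (E4), for some $L$ the sequence $g(Ln)\Gamma$ is a continuous image of an orbit in a totally ergodic nilsystem. The substitution $z\mapsto Lz$ is a rational automorphism of $G$ taking $g(n)$ to $g(Ln)$. So, after replacing $\Gamma$ by a commensurable lattice, we may write $g(n)\Gamma=\pi(T^nx_0)$, with $T$ a totally ergodic nilrotation and $\pi$ continuous.

For a matrix in $\mathfrak g$ with top right entry $b(z)$, let $\lambda_j$ take the value $(b(\partial)Q_j)(0)$. Note that $b(z)=e^{u\cdot z}$ would give $Q_j(u)$. The tuples of top right entries of elements of $\mathfrak s^P$ are linear combinations of the tuples
$$\Big(\prod_{l=1}^r\big(e^{P_j(x_l)z_l}-1\big)\Big)_j .$$
Expand the product and apply the relation with some of the $x_l$ set to zero. This shows that $(\lambda_j)_j$ annihilates $\mathfrak s^P$. But $z^k\mathsf e_{1,r+1}$ lies in $\mathfrak k_m$, and $\lambda_i$ is nonzero on it. Hence $\iota_i(\mathfrak k_m)\not\subseteq\mathfrak s^P$.

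The support of $\mu_P$ is therefore not invariant under the connected group $K_m$ acting on the $i$-th coordinate. So there are $\kappa\in K_m$ and real functions $F_j\in C(Y)$ such that $\int\bigotimes_jF_j\,d\mu_P\ne0$, with $F_i$ of the form $F\circ\kappa-F$. In particular, $E_{m-1}F_i=0$. Put $f_j=F_j\circ\pi$. Then $I_P(f)\ne0$, by (4) and Theorem 1.

The cube pattern has $\sigma_{(1,\dots,1)}(C)\le m-1$. To see this, take a relation $\sum_\omega Q_\omega(x+\omega\cdot h)=0$ with $x,h_1,\dots,h_m\in\mathbb R^r$, and differentiate once in a coordinate of each $h_a$. Only the term with $\omega=(1,\dots,1)$ survives.

Theorem 1 and Proposition 5 now give $|\!|\!|f_i|\!|\!|_m=0$. Thus $\mathcal{HK}_i\ge m$. This completes the proof of Theorem 3. ∎

## 7. Proof of Theorem 4

### 7.1 The bound $t-1$

We first treat $1$-relations. The proof counts sign changes, in the manner of Budan–Fourier arguments for splines.

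**Lemma 6.** *Let $t\ge1$, and let $c_0,\dots,c_t\in\mathbb R[y]$ have pairwise nonconstant differences. If $\sum_jQ_j(x-c_j(y))=0$, then $\deg Q_j\le t-1$ for all $j$.*

*Proof.* Order the $c_j$ so that $c_{j+1}(y)-c_j(y)\to+\infty$ as $y\to+\infty$. To a nonzero $S\in\mathbb R[x,y]$ of degree $d$ in $x$, attach the list
$$S,\ \partial_xS,\ \dots,\ \partial_x^dS.$$
Only finitely many $S$ will occur. Fix a large $u_0>0$, and then a much larger $y$. All entries of all lists are then nonzero at the points $x=c_j(y)\pm u_0$.

Let $V_j(S)$ count the adjacent pairs in the list with opposite signs at $x=c_j(y)+u_0$. Let $W_j(S)$ count the adjacent pairs with equal signs at $x=c_j(y)-u_0$. Put $V_j(0)=W_j(0)=0$.

By the Budan–Fourier theorem, the number of sign changes in the list is nonincreasing in $x$. Therefore
$$V_{j+1}(S)\le V_j(S),\qquad W_j(S)\le W_{j+1}(S),\qquad\deg_xS\le V_j(S)+W_{j+1}(S). \tag{6}$$

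Now use the coordinates $u=x-c_j(y)$ and $y$, so that $\partial_x=\partial_u$. The successive derivatives of a polynomial in $u$ alone have equal signs at $u_0$ and alternating signs at $-u_0$. Thus $V_j(Q(u))=W_j(Q(u))=0$. More generally, we claim that
$$V_j(S+Q(u))\le V_j(S)+1,\qquad W_j(S+Q(u))\le W_j(S)+1. \tag{7}$$

In these coordinates, the entries of the list that depend on $y$ form an initial segment. This segment has the same length for $S$ and for $S+Q(u)$. It also has the same signs, because $y$ is much larger than $u_0$. The remaining entries are successive derivatives of a polynomial in $u$ alone, so no pair among them is counted. Only the pair joining the two segments can increase the count. This proves (7).

For $0\le k<t$, put
$$S_k=\sum_{j\le k}Q_j(x-c_j)=-\sum_{j>k}Q_j(x-c_j).$$
Starting from $V_0(S_0)=0$, (6) and (7) give $V_k(S_k)\le k$. Starting from $W_t(S_{t-1})=0$ and going down, they give $W_{k+1}(S_k)\le t-1-k$. So $\deg_xS_k\le t-1$ by (6). Taking consecutive differences proves the lemma. ∎

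Now let $(Q_j)$ be an $r$-relation of a progression, and let $k=(k_1,\dots,k_r)$ satisfy $\sum_lk_l\ge t$. Partition the $t$ indices $j\ne i$ into possibly empty sets $J_1,\dots,J_r$ with $|J_l|\le k_l$. (A related covering argument, using commutators, appears in [Liu].)

Apply Lemma 6 to the indices $\{i\}\cup J_l$. It shows that if $Q(P_i)\in\sum_{j\in J_l}\mathbb R[P_j]$, then the coefficient of $u^{k_l}$ in $Q$ is zero. This is trivially true when $J_l$ is empty. Hence there is a linear form $\ell_l$ on $\mathbb R[x,y]$ that kills $\mathbb R[P_j]$ for $j\in J_l$ and sends each $Q(P_i)$ to the coefficient of $u^{k_l}$ in $Q$.

Apply $\ell_1\otimes\dots\otimes\ell_r$ to the $r$-relation. Every term with $j\ne i$ vanishes, and the remaining term is the coefficient of $u^k$ in $Q_i$. So this coefficient is zero, which proves (i). ∎

A monomial of degree at most $t-1$ involves at most $t-1$ variables. So $\sigma_i$ can be computed by finite-dimensional linear algebra, with $r=\max(1,t-1)$.

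### 7.2 Comparison with algebraic complexity

Clearly $\mathcal A_i\le\sigma_i$. Put $a=\mathcal A_i$, and take an $r$-relation with $\deg Q_i=m=a+k$, where $k\ge1$. We must show that $m\le2a-2$, or equivalently that $m\ge2k+2$. Let $Q$ be the homogeneous part of $Q_i$ of degree $m$.

Fix $v\in\{0,1\}^r$ and $h\in\mathbb R^r$. Substituting $(x_l,y_l)=(h_l+v_lx,\ v_ly)$ gives the $1$-relation
$$\sum_jQ_j\big(h+P_j(x,y)v\big)=0.$$
So $Q_i(h+uv)$ has no power of $u$ above $u^a$.

If $v_l=1$, we may also differentiate the relation in $x_l$ or in $y_l$ before substituting. Put $\tilde Q_j(u)=\int_0^u(\partial_lQ_j)(h+u'v)\,du'$. The two differentiated identities say that both partial derivatives of $\sum_j\tilde Q_j(P_j(x,y))$ vanish. This sum is zero at the origin, so $(\tilde Q_j)$ is a $1$-relation. Hence $(\partial_lQ_i)(h+uv)$ has no power of $u$ above $u^{a-1}$.

Now $Q(h+uv)=\sum_eu^{m-e}Q_{v,e}(h)$, where $Q_{v,e}$ is the Taylor term of $Q$ at $v$ of degree $e$. Taking top homogeneous parts, we conclude that

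* **(α)** $Q_{v,e}=0$ for all $e<k$;
* **(β)** $Q_{v,k}$ does not involve the $l$-th variable if $v_l=1$.

Put $w_l=u_l^2-u_l$. There is a unique expansion
$$Q=\sum_{J\subseteq[r]}B_J(w)\prod_{l\in J}u_l,\qquad\text{and}\qquad m=\max_{B_J\ne0}\big(|J|+2\deg B_J\big).$$
Let $e$ be the least degree of a term occurring in any $B_J$, and let $B_{J,e}$ be the part of $B_J$ of degree $e$. Near $v$ we have $w_l=\pm(u_l-v_l)$ to first order. So, up to these signs in the variables,
$$Q_{v,e}=\sum_{J\subseteq\operatorname{supp}v}B_{J,e}.$$
By inclusion–exclusion, this is nonzero for some $v$. Thus (α) gives $e\ge k$, and so $m\ge2k$.

Suppose that $m\le2k+1$. Then $B_J=0$ for $|J|\ge2$, and the other $B_J$ are homogeneous of degree $k$. Since $Q$ is homogeneous of degree $m>k$, taking $v=0$ gives $B_\emptyset=0$.

By (β) with $\operatorname{supp}v=\{l\}$, the polynomial $B_{\{l\}}$ does not involve $w_l$. By (β) with $\operatorname{supp}v=\{j,l\}$, neither does $B_{\{j\}}$. So every $B_{\{j\}}$ is constant, and hence zero because $k\ge1$. This gives $Q=0$, a contradiction, and proves (ii). ∎

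### 7.3 The counterexample

Write $w=x+y^3$. The progression is
$$P_j=x+jy\quad(0\le j\le4),\qquad P_5=w+2y^2,\qquad P_6=w-2y^2,\qquad P_7=w+2y.$$

**The algebraic complexity is $3$.** The identity $\sum_{j\le4}(-1)^j\binom4jP_j^3=0$ gives the lower bound. Derivatives of $1$-relations are $1$-relations. So, for the upper bound, it suffices to show that a relation with all degrees at most $4$ has all degrees at most $3$.

For such a relation, $S=\sum_{j\ge5}Q_j(P_j)$ has total degree at most $4$.

Suppose that $\max_{j\ge5}\deg Q_j\ge3$. Differentiating if necessary, assume that this maximum is $3$. Let $a,b,c$ be the cubic coefficients of $Q_5,Q_6,Q_7$. The coefficients of $y^9,y^8,y^7$ in $S(0,y)$ are
$$a+b+c,\qquad6(a-b),\qquad12(a+b)+6c.$$
They all vanish, so $a=b=c=0$. This is a contradiction.

Now let $a,b,c$ be the quadratic coefficients of $Q_5,Q_6,Q_7$. Modulo polynomials of total degree at most $3$,
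$$S\equiv(a+b+c)(w^2+4y^4)+4(a-b)wy^2 .$$
The coefficients of $y^6$ and $y^5$ give $a+b+c=0$ and $a=b$. So $\deg S\le3$. The five forms $(x+jy)^4$ are linearly independent, so $\deg Q_j\le3$ for $j\le4$ as well.

**There is a $2$-relation of degree $4$.** Put $P_j'=P_j(x',y')$ and $\Theta(u,u')=uu'(u-u')^2$. Since $\Theta$ is homogeneous of degree $4$,
$$\sum_{j=0}^4(-1)^j\binom4j\Theta(P_j,P_j')=24\,\Theta(y,y').$$
Direct expansion gives
$$P_5P_5'+P_6P_6'-2P_7P_7'=-4\Theta(y,y')-4(xy'+x'y)-8yy',$$
$$2P_2P_2'-2P_0P_0'=4(xy'+x'y)+8yy'.$$
Therefore
$$\sum_{j=0}^4(-1)^j\binom4j\Theta(P_j,P_j')+6\big(P_5P_5'+P_6P_6'-2P_7P_7'+2P_2P_2'-2P_0P_0'\big)=0 .$$
So $\sigma_j\ge4$ for $0\le j\le4$. Part (ii) gives $\sigma_j\le4$ for all $j$. This proves (iii). ∎
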